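\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oo}{\mathcal O}
\newcommand{\vp}{\varpi}
\newcommand{\id}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Wh}{\mathsf W}
\newcommand{\kk}{\mathsf k}
\newcommand{\qq}{\mathsf q}
\newcommand{\pa}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
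\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Orb}{Orb}

\begin{document}
\title{Local newforms and hybrid subconvexity for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By rescaling the vector in the Jacquet--Rallis fundamental lemma, we obtain an explicit transfer and a lower bound for the local periods of newforms. From this we deduce a subconvex bound in the hybrid level aspect for central $L$-values on $U(n+1)\times U(n)$, for every $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real number field, $E$ a totally imaginary quadratic extension of $F$, and $n\geq1$. Fix a finite set $S$ of finite places of $F$. We require that $S$ contain the places dividing $2\operatorname{disc}(E/\Q)$, the places whose residue field has at most $n$ elements, and a set of generators of the narrow class group of $F$.

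Let $\Pi$ and $\Sigma$ be regular algebraic, conjugate self-dual, cuspidal automorphic representations of $\GL_{n+1}(\A_E)$ and $\GL_n(\A_E)$. We let them vary subject to the following conditions.
\begin{enumerate}
\item[(a)] Their archimedean components are fixed. At one archimedean place their parameters $\bigoplus_i(z/\bar z)^{a_i}$ and $\bigoplus_j(z/\bar z)^{-b_j}$ interlace: $a_1>b_1>a_2>\dots>b_n>a_{n+1}$.
\item[(b)] Their conductor exponents above $S$ are at most a fixed integer $c_0$.
\item[(c)] Away from $S$ their conductors are $\fN\oo_E$ and $\fM\oo_E$ respectively, where $\fN$ and $\fM$ are coprime ideals of $\oo_F$.
\end{enumerate}
Write $N$ and $M$ for the absolute norms of $\fN$ and $\fM$, and $L(s,\Pi\times\Sigma)$ for the finite part of the Rankin--Selberg $L$-function. The main result is the following bound.

\begin{thm}\label{thm:main}
For every $\varepsilon>0$,
\[
L(\tfrac12,\Pi\times\Sigma)\ll (NM)^{\varepsilon}\,(N^n+M^n).
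\]
The implied constant depends only on $\varepsilon$, $E/F$, $n$, $S$, $c_0$ and the archimedean components.
\end{thm}

The analytic conductor of this $L$-function is $Q\asymp N^{2n}M^{2n+2}$, and the convexity bound is $Q^{1/4+\varepsilon}$. The two terms in Theorem \ref{thm:main}, divided by $Q^{1/4}$, have sizes $(N^n/M^{n+1})^{1/2}$ and $(M^{n-1}/N^n)^{1/2}$. This gives subconvexity.

\begin{cor}\label{cor:sub}
If $\delta>0$ and $M^{1-1/n+\delta}\leq N\leq M^{1+1/n-\delta}$, then
\[
L(\tfrac12,\Pi\times\Sigma)\ll Q^{\frac14-\frac{n\delta}{8n+8}+\varepsilon}.
\]
If $N\asymp M$, then $L(\frac12,\Pi\times\Sigma)\ll Q^{\frac14-\frac1{8n+4}+\varepsilon}$.
\end{cor}

Bounds in which two coprime levels grow together have been studied in low rank. For $n=1$, bounds of the shape of Theorem \ref{thm:main} are due to Michel and Ramakrishnan \cite{MR} and to Feigon and Whitehouse \cite{FW}. Kumar, Munshi and Singh \cite{KMS} used the delta method to treat $\GL_3\times\GL_2$ over $\Q$ with two prime levels. Michel, Ramakrishnan and Yang \cite{MRY} computed a first moment on $U(2,1)\times U(1,1)$. In arbitrary rank, subconvexity on $U(n+1)\times U(n)$ was proved by Nelson \cite{Nelson} in the spectral aspect, by Marshall \cite{Marshall} in the depth aspect, and by Hu and Nelson \cite{HN} in horizontal aspects. These three works need a uniform growth hypothesis, which keeps the local conductor from dropping. That hypothesis excludes squarefree levels, for instance.

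Theorem \ref{thm:main} places no condition on the factorization of $\fN$ and $\fM$, or on the local components there. To our knowledge, Corollary \ref{cor:sub} is the first subconvex bound in arbitrary rank that allows prime or squarefree levels, and the first bound of this hybrid type for any $n\geq3$. It does not give subconvexity when one of the two levels is fixed.

The proof starts from the Ichino--Ikeda formula, so it needs test vectors whose local periods are large. We get them by the method of Dang \cite{Dang}, who extended an argument of Rapoport, Smithling and Zhang \cite{RSZ}. One rescales the vector variable in the Jacquet--Rallis fundamental lemma to obtain an explicit transfer at deep level, and then evaluates the spherical character on the general linear side.

To state the local result, let $F$ denote for the moment the completion at a finite place outside $S$. Let $V=W\oplus Ee$ be an orthogonal sum of hermitian spaces with $\dim W=n$ and $\val\pa{e,e}=c\geq0$. Put $G=U(V)$ and $H=U(W)$. We say that a lattice $\Lambda\subset V$ is
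\begin{itemize}
\item of \emph{type I} if $\Lambda=L\oplus\oo_Ee$ with $L$ self-dual in $W$;
\item of \emph{type II} if $c\geq1$, $\Lambda$ is self-dual, and $\pa{\Lambda,e}=\oo_E$.
\end{itemize}
In both cases let $K$ be the kernel of $U(\Lambda)\to\GL(\Lambda^\vee/\Lambda)$, and put $K_H=K\cap H$. For tempered representations $\pi$ of $G$ and $\sigma$ of $H$, the local period is
\[
\alpha(\phi'\otimes\phi)=\int_H\pa{\sigma(h)\phi',\phi'}\pa{\pi(h)\phi,\phi}\,dh,
\qquad \phi'\in\sigma,\ \phi\in\pi .
\]
We call $\sigma\boxtimes\pi$ distinguished if $\Hom_H(\sigma\otimes\pi,\mathbb C)\neq0$.

\begin{thm}\label{thm:local}
Let $\sigma\boxtimes\pi$ be irreducible, tempered and distinguished, with base change $\Sigma\boxtimes\Pi$. Suppose that either
\begin{enumerate}
\item[(I)] $\Sigma$ is unramified and $\Pi$ has conductor exponent $c$, or
\item[(II)] $\Pi$ is unramified and $\Sigma$ has conductor exponent $c\geq1$.
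\end{enumerate}
Then $V$ contains a lattice of the corresponding type. For any such lattice there are unit vectors $\phi'\in\sigma^{K_H}$ and $\phi\in\pi^K$ with
\[
\alpha(\phi'\otimes\phi)\gg_n\vol(K_H).
\]
\end{thm}

\begin{rmk}
At inert places, case (I) is a consequence of Dang's work. Case (II), where the smaller group is the ramified one, needs a different transfer statement (Theorem \ref{thm:transferII}). For $c=1$, transfers at that level were studied by Li, Rapoport and Zhang \cite{LRZ}.
\end{rmk}

With these vectors, Cauchy--Schwarz reduces Theorem \ref{thm:main} to counting the vectors of one given length in a hermitian lattice of large discriminant. We do not have a sharp bound for a single lattice. However, the count may be averaged at no cost over the centre of $U(W)$ at the places dividing $\fM$. After this averaging it becomes a count of lattice points in a ball. For $n=1$ this is the mechanism of \cite{MR,FW}. Equivariance under the centre of $H$ is also used, in a different way, in \cite{Nelson}.

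Section \ref{sec:not} fixes the local conventions. Section \ref{sec:transfer} proves the transfer statement, and Section \ref{sec:char} deduces Theorem \ref{thm:local}. Section \ref{sec:global} contains the lattice count and the proof of Theorem \ref{thm:main}. The results depend on one another as follows.
\[
\begin{array}{ccccccc}
\text{Lemma \ref{lem:lattice}}&\Rightarrow&\text{Theorem \ref{thm:transferII}}&\Rightarrow&\text{Theorem \ref{thm:local}}&\Rightarrow&\text{Theorem \ref{thm:main}}\\
&&&&\Uparrow&&\Uparrow\\
&&&&\text{Lemmas \ref{lem:size}, \ref{lem:gauss}}&&\text{Proposition \ref{prop:count}}
\end{array}
\]

\section{Notations and measures}\label{sec:not}

\subsection{Notations}
Until the end of Section \ref{sec:char}, $F$ is a $p$-adic field with $p$ odd, uniformizer $\vp$ and residue field of size $q>n$. The algebra $E$ is either the unramified quadratic extension (the inert case) or $F\times F$ (the split case), and $\eta$ is the associated character of $F^\times$. Additive characters of local fields are unramified. In these sections the constants implied by $\ll$ and $\asymp$ depend only on $n$.

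Let $e_1,e_2,\dots$ be the standard column vectors. We embed $\GL_n$ in $\GL_{n+1}$ by $h\mapsto\diag(h,1)$. For a column vector $y$ of length $n$ put $u(y)=\left(\begin{smallmatrix}1_n&y\\0&1\end{smallmatrix}\right)$. Over a local field with ring of integers $\oo$, define
\[
K_k(j)=\{g\in\GL_k(\oo): ge_k\equiv e_k \bmod \vp^j\},\qquad
R_j=u(\vp^{-j}e_n)\,\GL_{n+1}(\oo)\,u(\vp^{-j}e_n)^{-1}.
\]
A direct computation gives $R_j\cap\GL_n=K_n(j)$.

\begin{lem}\label{lem:II}
Put $m=\pa{e,e}$. The lattices of type II, if there are any, form one $H$-orbit. Each of them has the form
\[
\Lambda=\{l+tw_0+(b/m)e:\ l\in L_0,\ t,b\in\oo_E,\ t\equiv b \bmod m\},
\]
where $L_0\subset W$ is self-dual of rank $n-1$ in its span, and $w_0\in W$ is orthogonal to $L_0$ with $\pa{w_0,w_0}=-1/m$.
\end{lem}

\begin{proof}
Choose $e'\in\Lambda$ with $\pa{e',e}=1$. By Hensel's lemma, after adding a multiple of $e$ and rescaling by a unit, we may assume that $e'$ is isotropic. Then $\oo_Ee+\oo_Ee'$ is unimodular, so $\Lambda=(\oo_Ee+\oo_Ee')\oplus L_0$ with $L_0$ unimodular. The lattice $L_0$ is unique up to isometry, which gives the first claim. For the second, take $w_0=e'-e/m$.
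\end{proof}

Lattices of type II exist exactly when $c\geq1$ and $V$ has a self-dual lattice, because a self-dual lattice of rank at least two contains a hyperbolic plane.

In the split case we identify $G$ with $\GL_{n+1}(F)$ and $H$ with $\GL_n(F)$. In suitable coordinates, $K=K_{n+1}(c)$ for type I and $K=R_c$ for type II.

\subsection{Measures}\label{sec:meas}
We use the measures of \cite[Section 2.2]{Dang}, which are those of \cite{BPcomp}. On general linear groups and their unipotent subgroups, the integral points have volume $\asymp1$. Thus $\vol K_k(j)\asymp\qq^{-jk}$ over a field with residue cardinality $\qq$.

On a unitary group, the measure is $L(1,\eta)$ times the one induced by the self-dual measure on the Lie algebra for the pairing $\tr(XY)$. The stabilizer of a self-dual lattice of rank $k$ has volume $\prod_{i=2}^{k}(1-\eta(\vp)^iq^{-i})$. For $\Lambda$ of type I,
\begin{equation}\label{eq:vol}
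\vol U(\Lambda)\asymp q^{-cn},\qquad \vol K\asymp q^{-c(n+1)} .
\end{equation}
In the inert case this is computed in \emph{loc.\ cit.}, and in the split case it is an index computation. The group $U(\Lambda)$ acts on $\Lambda^\vee/\Lambda\cong\oo_E/\vp^c$ by scalars of norm one, and these lift to the centre of $G$. Hence every $K$-fixed vector in an irreducible representation is an eigenvector of $U(\Lambda)$.

\section{A transfer statement for primitive vectors}\label{sec:transfer}

In this section $E$ is a field. After scaling $e$ by a unit we have $\pa{e,e}=\vp^c$. There are two possibilities for $W$, and exactly one of the two resulting spaces $V$ has a self-dual lattice.

\subsection{Orbital integrals and spherical characters}
Put $G'=\GL_n(E)\times\GL_{n+1}(E)$ and $S_{n+1}=\{s\in\GL_{n+1}(E):s\bar s=1\}$. Write $\eta(g)=(-1)^{\val\det g}$ for an invertible matrix $g$ over $E$. For $f\in C_c^\infty(H\times G)$ and $f'\in C_c^\infty(G')$ set
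\begin{align*}
\tilde f(\gamma)&=\int_Hf(h,h\gamma)\,dh,\\
\tilde f'(g\bar g^{-1})&=\int_{\GL_n(E)}\int_{\GL_{n+1}(F)}f'(h_1,h_1gh_2)\,\eta(gh_2)^n\,dh_2\,dh_1 .
\end{align*}
For $\gamma\in G$ and $s\in S_{n+1}$ that are regular semisimple relative to $H$ and $\GL_n(F)$, put
\[
\Orb(\gamma,f)=\int_H\tilde f(h^{-1}\gamma h)\,dh,\qquad
\Orb(s,f')=\int_{\GL_n(F)}\tilde f'(h^{-1}sh)\,\eta(h)\,dh .
\]
Let $\Omega(s)=(-1)^{\val\det(e_{n+1}^ts^i)_{0\leq i\leq n}}$. The elements $\gamma$ and $s$ match if they are conjugate under $\GL_n(E)$, where $\gamma$ is written in a basis of $W$ followed by $e$. The functions $f$ and $f'$ match if $\Orb(\gamma,f)=\Omega(s)\Orb(s,f')$ for all matching $\gamma$ and $s$.

We realize tempered representations of general linear groups in their Whittaker models, with opposite characters for $\GL_n$ and $\GL_{n+1}$. Let $N_k$ be the upper triangular unipotent subgroup of $\GL_k$. Fix a unit $\tau$ with $\bar\tau=-\tau$, and put $\epsilon_k=\diag(\tau^{k-1},\dots,\tau,1)$. Define
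\begin{align*}
\lambda(\Wh'\otimes\Wh)&=\int_{N_n(E)\backslash\GL_n(E)}\Wh'(h)\Wh(h)\,dh,\\
\beta(\Wh)&=\int_{N_{k-1}(F)\backslash\GL_{k-1}(F)}\Wh(\epsilon_kh)\,\eta(h)^{k-1}\,dh,\\
\|\Wh\|^2&=\int_{N_{k-1}(E)\backslash\GL_{k-1}(E)}|\Wh(h)|^2\,dh,
\end{align*}
where in the last two lines $\Wh$ is a Whittaker function on $\GL_k(E)$. All three integrals converge absolutely. The norm is $\GL_k(E)$-invariant, and $|\beta|$ is invariant under the mirabolic subgroup of $\GL_k(F)$. The two spherical characters are
\[
I(f')=\sum_{\xi}\lambda\big((\Sigma\boxtimes\Pi)(f')\xi\big)\,\overline{(\beta\otimes\beta)(\xi)},\qquad
J(f)=\int_H\tr\big((\sigma\boxtimes\pi)(h)\,(\sigma\boxtimes\pi)(f)\big)\,dh,
\]
where $\xi$ runs over an orthonormal basis of $\Sigma\boxtimes\Pi$.

\begin{thm}[{Beuzart-Plessis \cite[Theorem 3.5.7]{BPcomp}}]\label{thm:BP}
Let $\sigma\boxtimes\pi$ be irreducible, tempered and distinguished, with base change $\Sigma\boxtimes\Pi$. If $f$ matches $f'$, then $|I(f')|=L(1,\eta)^{-1}|J(f)|$.
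\end{thm}

\subsection{The transfer statements}
For compact open subgroups $K\subset G$ and $K'\subset\GL_{n+1}(E)$, put $K'_n=K'\cap\GL_n(E)$ and
\[
f[K]=\frac{\id_{K_H}\otimes\id_K}{\vol(K_H)^2},\qquad
f'[K']=\frac{\id_{K'_n}\otimes\id_{K'}}{\vol(K'_n)\vol(K'\cap\GL_n(F))\vol(K'\cap\GL_{n+1}(F))}.
\]
In this section $K_{n+1}(c)$ and $R_j$ are taken over $E$. Dang's homogeneous transfer theorem reads as follows.

\begin{thm}[{\cite[Section 3.2]{Dang}}]\label{thm:transferI}
The function $f'[K_{n+1}(c)]$ matches $f[K]$ if $V$ has a lattice of type I with group $K$. It matches $0$ on the other space.
\end{thm}

We prove the counterpart for type II.

\begin{thm}\label{thm:transferII}
Let $c\geq1$. The function
\[
f'[R_c]+\big(1-(-1)^n\big)\sum_{j=0}^{c-1}f'[R_j]
\]
matches $f[K]$ if $V$ has a lattice of type II with group $K$. It matches $0$ on the other space.
\end{thm}

For an $\oo_F$-lattice $L=g\oo_F^{n+1}$, put $\sgn L=\eta(g)$ and $L_E=L\otimes\oo_E$. Let $\mathcal X_j$ be the $\GL_n(F)$-orbit of $u(\vp^{-j}e_n)\oo_F^{n+1}$, and let
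\[
X_j(s)=\sum_{L\in\mathcal X_j,\ sL_E=L_E}\sgn L .
\]

\begin{lem}[lattice version]\label{lem:lattice}
Let $c\geq 1$, and let $\gamma$ and $s$ match. The number of $\gamma$-stable lattices of type II in $V$ equals
\[
\Omega(s)\Big(X_c(s)+\big(1-(-1)^n\big)\sum_{j=0}^{c-1}X_j(s)\Big).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:transferII} assuming Lemma \ref{lem:lattice}]
For $f=f[K]$ we have $\tilde f=\id_K/\vol(K_H)$. By Lemma \ref{lem:II}, $\Orb(\gamma,f)$ is therefore the number of $\gamma$-stable lattices of type II. On the other space this number is zero.

Let $L=u(\vp^{-j}e_n)\oo_F^{n+1}$, so that $R_j$ is the stabilizer of $L_E$. The element $g\bar g^{-1}$ lies in $R_j$ if and only if $g^{-1}L_E$ is stable under conjugation. Since $E/F$ is unramified, this holds if and only if $gh_2\in R_j$ for some $h_2\in\GL_{n+1}(F)$. Such $h_2$ form one coset of $R_j\cap\GL_{n+1}(F)$, and $\eta$ is trivial on $R_j$. So for $f'=f'[R_j]$ we get $\tilde f'=\id_{R_j\cap S_{n+1}}/\vol(R_j\cap\GL_n(F))$. Hence $\Orb(s,f'[R_j])=X_j(s)$, and the theorem follows from Lemma \ref{lem:lattice}.
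\end{proof}

\subsection{Proof of Lemma \ref{lem:lattice}}
We use the Jacquet--Rallis fundamental lemma in the following form. Let $\gamma\in U(V)$ and $x\in V$, and let $s\in S_{n+1}$. Let $v$ be a column vector and $v^*$ a row vector over $F$. Suppose that $(\gamma,x,\pa{\cdot,x})$ and $(s,v,v^*)$ are regular semisimple and conjugate under $\GL_{n+1}(E)$. Then
\begin{equation}\label{eq:JR}
\#\{\Lambda=\Lambda^\vee:\ \gamma\Lambda=\Lambda,\ x\in\Lambda\}
=(-1)^{\val\det(v^*s^i)_{0\leq i\leq n}}
\sum_{\substack{L:\ sL_E=L_E\\ v\in L,\ v^*(L)\subset\oo_F}}\sgn L .
\end{equation}
With a self-adjoint operator in place of $\gamma$ and a matrix over $F$ in place of $s$, this is \cite[Theorem 1]{BPfl}.

To pass to \eqref{eq:JR}, note that both sides vanish unless the characteristic polynomial of $\gamma$ is integral. If it is integral, then since $q+1>n+1$ there is $\zeta\in E$ of norm one such that $\det(\gamma-\zeta)$ is a unit. The operator $A=\tau^{-1}(\gamma+\zeta)(\gamma-\zeta)^{-1}$ is self-adjoint, and $\oo_E[A]=\oo_E[\gamma]$. The same formula applied to $s$ gives a matrix $B$ over $F$ with $\oo_E[B]=\oo_E[s]$. Replacing $(\gamma,s)$ by $(A,B)$ changes neither side of \eqref{eq:JR}.

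Now let $\gamma$ and $s$ match, and put $v=\vp^ce_{n+1}$ and $v^*=e_{n+1}^t$. We apply \eqref{eq:JR} twice. The first application is to $(\gamma,e)$ and $(s,v,v^*)$, where the sign in front is $\Omega(s)$. The second is to the rescaled data $(\gamma,\vp^{-1}e)$ and $(s,\vp^{-1}v,\vp^{-1}v^*)$, where the sign is $\epsilon\,\Omega(s)$ with $\epsilon=(-1)^{n+1}$. The difference of the two left sides counts the self-dual $\gamma$-stable lattices in which $e$ is primitive. These are the $\gamma$-stable lattices of type II.

For a lattice $L$, define integers $a$ and $b$ by $v\in\vp^aL\smallsetminus\vp^{a+1}L$ and $v^*(L)=\vp^b\oo_F$. Then $a+b\leq c$, since $v^*v=\vp^c$. The difference of the two right sides is
\[
\Omega(s)\sum_{sL_E=L_E}\big(\id_{a,b\geq0}-\epsilon\,\id_{a,b\geq1}\big)\sgn L .
\]
The group $\GL_{n+1}(\oo_F)$ acts transitively on pairs of a primitive column and a primitive row with given product. The stabilizer of $(v,v^*)$ in $\GL_{n+1}(F)$ is $\GL_n(F)$. So the lattices with given $(a,b)$ form one $\GL_n(F)$-orbit. This orbit contains $\vp^bu(\vp^{-j}e_n)\oo_F^{n+1}$ with $j=c-a-b$, and so it equals $\vp^b\mathcal X_j$. We have $\sgn(\vp^bL)=\epsilon^b\sgn L$. Therefore the coefficient of $X_{c-k}(s)$ is
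\[
\sum_{b=0}^k\epsilon^b-\epsilon\sum_{b=1}^{k-1}\epsilon^b .
\]
This equals $1$ for $k=0$, and $1+\epsilon$ for $1\leq k\leq c$. \qed

\section{Estimation of local characters}\label{sec:char}

In this section $\kk=E$ in the inert case and $\kk=F$ in the split case. Let $\oo$ be its ring of integers, $\qq$ its residue cardinality, and $\psi$ the additive character used for the Whittaker models. We define $\lambda$ and $\|\cdot\|$ over $\kk$ by the formulas of Section \ref{sec:transfer}.

\subsection{Newforms on general linear groups}
Let $\Theta$ be an irreducible tempered representation of $\GL_k(\kk)$ with conductor exponent $c$. Write $L(s,\Theta)=\prod_{i=1}^r(1-x_i\qq^{-s})^{-1}$. Then $|x_i|\leq1$, and $r=k$ only if $c=0$.

By \cite{JPSS}, $\Theta^{K_k(j)}=0$ for $j<c$, and $\Theta^{K_k(c)}$ is a line. This line is spanned by
\[
\Wh_\Theta^\sharp=\Theta\big(\diag(\vp^c1_{k-1},1)\big)\Wh_\Theta ,
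\]
where $\Wh_\Theta$ is the essential Whittaker function. The function $\Wh_\Theta$ is fixed by the matrices in $\GL_k(\oo)$ with last row congruent to $e_k^t$ modulo $\vp^c$. By \cite{Matringe,Miyauchi}, for $\kappa\in\Z^{k-1}$ and $t=\diag(\vp^{\kappa},1)$ we have
\begin{equation}\label{eq:shintani}
\Wh_\Theta(t)=\delta_k(t)^{1/2}s_\kappa(x_1,\dots,x_r)
\end{equation}
if $\kappa$ is a partition, and $\Wh_\Theta(t)=0$ otherwise. Here $\delta_k$ is the modulus character of the Borel subgroup and $s_\kappa$ is the Schur polynomial.

\begin{lem}\label{lem:size}
We have $\|\Wh_\Theta^\sharp\|=\|\Wh_\Theta\|\asymp1$. In the inert case $|\beta(\Wh_\Theta^\sharp)|=|\beta(\Wh_\Theta)|\asymp1$. If $\Sigma$ and $\Pi$ are tempered representations of $\GL_n(\kk)$ and $\GL_{n+1}(\kk)$ and $\Sigma$ is unramified, then $|\lambda(\Wh_\Sigma\otimes\Wh_\Pi^\sharp)|\asymp1$.
\end{lem}

\begin{proof}
Translation by $\diag(\vp^c1_{k-1},1)$ changes none of the three absolute values, so we may work with $\Wh_\Theta$. We use the Iwasawa decomposition, \eqref{eq:shintani}, and the identities of Cauchy and Littlewood \cite[I.4, I.5]{Macdonald}. Up to volumes $\asymp1$ they give the following.

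First, $\|\Wh_\Theta\|^2=\sum_\kappa|s_\kappa(x)|^2\qq^{-|\kappa|}$, which lies between $1$ and $(1-\qq^{-1})^{-k^2}$.

Second, with $y_i=(-1)^{k-1}x_i/q$,
\[
\beta(\Wh_\Theta)=\sum_\kappa s_\kappa(y)=\prod_i(1-y_i)^{-1}\prod_{i<j}(1-y_iy_j)^{-1},
\]
with an additional factor $1-y_1\cdots y_k$ when $r=k$.

Third, $\lambda(\Wh_\Sigma\otimes\Wh_\Pi)=L(\frac12,\Pi\times\Sigma)$.

The last two quantities are products of boundedly many factors $(1-z)^{\pm1}$ with $|z|\leq 3^{-1/2}$.
\end{proof}

\subsection{A Gauss sum estimate}
The next lemma concerns a single unipotent translate of the spherical vector. Sums of such translates were used as test vectors by Booker, Krishnamurthy and Lee \cite{BKL}, and the evaluation at $\Phi_0$ below follows their idea.

\begin{lem}\label{lem:gauss}
Let $\Pi$ be an unramified tempered representation of $\GL_{n+1}(\kk)$. Let $\Sigma$ be a tempered representation of $\GL_n(\kk)$ with conductor exponent $c\geq1$. Then
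\[
\big|\lambda\big(\Wh_\Sigma^\sharp\otimes\Pi(u(\vp^{-c}e_n))\Wh_\Pi\big)\big|\gg\qq^{-cn/2}.
\]
\end{lem}

\begin{proof}
Let $\mathcal F$ be the Hilbert space of functions on the set $(\oo/\vp^c)^n$ of row vectors, with its probability measure. We view these as functions on $\kk^n$ supported on $\oo^n$. For $\Phi\in\mathcal F$ define a linear form on $\Sigma$ by
\[
\ell_\Phi(\Wh)=\int_{N_n(\kk)\backslash\GL_n(\kk)}\Wh(h)\,\Wh_\Pi(h)\,\Phi(e_n^th)\,dh .
\]
The map $\Phi\mapsto\ell_\Phi$ is $\GL_n(\oo)$-equivariant. Its values lie in the finite dimensional Hilbert space of forms invariant under the principal congruence subgroup of level $\vp^c$. Let $T$ be the square of its Hilbert--Schmidt norm. We estimate $T$ in two ways.

The characters $\psi_y(x)=\psi(xy)$, for $y\in\vp^{-c}\oo^n/\oo^n$, form an orthonormal basis of $\mathcal F$. Since $\Wh_\Pi(h)=0$ unless $e_n^th$ is integral, we have
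\[
\ell_{\psi_y}(\Wh)=\lambda\big(\Wh\otimes\Pi(u(y))\Wh_\Pi\big).
\]
If $y$ has exact order $\vp^j$, this form is invariant under a conjugate of $K_n(j)$. It therefore vanishes for $j<c$. The vectors $y$ with $j=c$ form one $\GL_n(\oo)$-orbit, so the corresponding forms have a common norm $z$. For $y=\vp^{-c}e_n$ this norm is attained on the line $\Sigma^{K_n(c)}$. Thus the left side of the lemma equals $z\|\Wh_\Sigma^\sharp\|$, and
\[
T\leq\qq^{cn}z^2 .
\]

Next, let $\omega$ be the central character of $\Sigma$. Put $\Phi_0(x)=\omega(x_n)^{-1}$ if $x_1\equiv\dots\equiv x_{n-1}\equiv0 \bmod\vp^c$ and $x_n$ is a unit, and $\Phi_0(x)=0$ otherwise. Let $\Gamma\subset\GL_n(\oo)$ be the stabilizer of the support of $\Phi_0$, and let $d$ be its index. Then $\Phi_0$ has $d$ translates with disjoint supports. In particular $\|\Phi_0\|^2\leq1/d$, and
\[
T\geq d\,\frac{\|\ell_{\Phi_0}\|^2}{\|\Phi_0\|^2}\geq d^2\,\frac{|\ell_{\Phi_0}(\Wh_\Sigma)|^2}{\|\Wh_\Sigma\|^2}.
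\]
The integrand of $\ell_{\Phi_0}(\Wh_\Sigma)$ is right $\Gamma$-invariant and is supported on $N_n(\kk)\GL_{n-1}(\kk)\Gamma$. Let $x$ and $x'$ be the parameters in \eqref{eq:shintani} for $\Pi$ and $\Sigma$. There are at most $n-1$ of the $x_j'$. So, up to a volume $\asymp1$,
\[
d\,\ell_{\Phi_0}(\Wh_\Sigma)=\sum_\kappa s_\kappa(x)s_\kappa(x')\qq^{-|\kappa|/2}=\prod_{i,j}(1-x_ix'_j\qq^{-1/2})^{-1}.
\]
This has absolute value $\asymp1$. By Lemma \ref{lem:size} we get $T\gg1$, and hence $z\gg\qq^{-cn/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
The form $\alpha$ is positive semidefinite, and it has rank at most one by \cite{AGRS}. Let $\mathcal A$ be its trace on $\sigma^{K_H}\otimes\pi^K$. In case (I) the group $K_H$ is hyperspecial, and in case (II) the group $K$ is. So one of the two factors has dimension at most one. If $\mathcal A\neq0$, it follows that $\mathcal A=\alpha(\phi'\otimes\phi)$ for some unit vectors $\phi'$ and $\phi$. It is therefore enough to show that the lattice exists and that $\mathcal A\gg\vol(K_H)$.

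\emph{The inert case.} In case (I) let $f'=f'[K_{n+1}(c)]$. Only the line spanned by $\Wh_\Sigma\otimes\Wh_\Pi^\sharp$ contributes to $I(f')$. By Lemma \ref{lem:size},
\[
|I(f')|\asymp\frac{\vol K_{n+1}(c)}{\vol(K_{n+1}(c)\cap\GL_{n+1}(F))}\asymp q^{-c(n+1)} .
\]
In case (II) let $f'$ be the function in Theorem \ref{thm:transferII}. For $j<c$ we have $I(f'[R_j])=0$, because $\Sigma^{K_n(j)}=0$. Only the line spanned by $\Wh_\Sigma^\sharp\otimes\Pi(u(\vp^{-c}e_n))\Wh_\Pi$ contributes to $I(f'[R_c])$. The element $u(\vp^{-c}e_n)$ lies in the mirabolic subgroup of $\GL_{n+1}(F)$. So Lemmas \ref{lem:size} and \ref{lem:gauss}, with $\qq=q^2$, give
\[
|I(f')|\gg\frac{\qq^{-cn/2}}{\vol(R_c\cap\GL_n(F))}\asymp1 .
\]

In both cases $I(f')\neq0$. By Theorem \ref{thm:BP}, $f'$ cannot match $0$ on our space. So by Theorems \ref{thm:transferI} and \ref{thm:transferII}, a lattice of the required type exists and $f'$ matches $f[K]$. By Section \ref{sec:meas}, the two estimates above both say that $|I(f')|\gg\vol(K)$. On the other hand,
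\[
J(f[K])=\vol(K)\,\mathcal A/\vol(K_H).
\]
Theorem \ref{thm:BP} now gives $\mathcal A\gg\vol(K_H)$.

\emph{The split case.} Both types of lattice exist. By \cite[Proposition 4.10]{Zhang}, $\alpha$ equals $|\lambda|^2$ times a constant $\asymp1$, when the inner products are those given by $\|\cdot\|$. In case (I), Lemma \ref{lem:size} gives $\mathcal A\asymp1\asymp\vol(K_H)$. In case (II), Lemmas \ref{lem:size} and \ref{lem:gauss} give $\mathcal A\gg q^{-cn}\asymp\vol(K_H)$. \qed

\section{Subconvexity}\label{sec:global}

We return to the global setting. Implied constants may now depend on the data listed in Theorem \ref{thm:main}. We use freely that a constant raised to the number of primes dividing $\fN\fM$ is $O((NM)^\varepsilon)$. We may assume that $L(\frac12,\Pi\times\Sigma)\neq0$.

\subsection{The period and the test vectors}
By our assumption on $S$, there are totally positive $\nu,\mu\in\oo_F$ that generate $\fN$ and $\fM$ away from $S$ and have bounded valuations on $S$. Their norms are $\asymp N$ and $\asymp M$. Put $m=\nu\mu$.

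The representations $\Pi$ and $\Sigma$ are tempered at every place \cite{Caraiani}. They are hermitian in the sense of \cite{BPLZZ}, since the sign can be read off at an archimedean place. We apply the Gan--Gross--Prasad conjecture, proved in \cite[Theorem 1.8]{BPLZZ}, and scale the forms by $m$. This gives a hermitian space $V=W\oplus Ee$ with $\dim W=n$ and $\pa{e,e}=m$. It also gives cuspidal representations $\pi$ of $G=U(V)$ and $\sigma$ of $H=U(W)$, with base changes $\Pi$ and $\Sigma$, on which the period
\[
P(\phi'\otimes\phi)=\int_{[H]}\phi'(x)\phi(x)\,dx,\qquad [H]=H(F)\backslash H(\A_F),
\]
is not identically zero. Each $\sigma_v\boxtimes\pi_v$ is then distinguished. It is tempered with base change $\Sigma_v\boxtimes\Pi_v$ by \cite{Mok,KMSW}.

A tempered Vogan packet contains exactly one distinguished member \cite{BPlocal}. At the place singled out in (a), the classical branching law shows that this member lives on the compact pair. Hence $V$ and $W$ are anisotropic.

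We use Tamagawa measures. Up to a fixed constant they are the products of the local measures of Section \ref{sec:meas}, which can be defined in the same way at every place. At each place in $S$, the triple $(V_v,W_v,\oo_{E,v}e)$ lies in a finite set of isomorphism classes. So does $(V_v,W_v,e/\sqrt{m_v})$ at each archimedean place. We identify these triples with fixed representatives.

We now choose unit vectors $\phi_v\in\pi_v$ and $\phi_v'\in\sigma_v$. At finite places we also choose lattices $\Lambda_v$ and compact open subgroups $\widetilde K_v\subset G(F_v)$ that stabilize them.

\emph{Finite places outside $S$.} We apply Theorem \ref{thm:local}, in case (II) if $v\mid\fM$ and in case (I) otherwise. Put $\widetilde K_v=U(\Lambda_v)$. Then $\widetilde K_v\cap H(F_v)$ is the group $K_H$ of that theorem, and $\phi_v$ is an eigenvector of $\widetilde K_v$. At almost all places we take $\Lambda_v$ to be the completion of one global lattice.

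\emph{Archimedean places.} Only finitely many representations occur. For each of them we fix vectors, finite under maximal compact subgroups, with $\alpha_v(\phi_v'\otimes\phi_v)>0$. We also fix $f_v\in C_c^\infty(G(F_v))$ with $\pi_v(f_v)\phi_v=\phi_v$.

\emph{Places in $S$.} Here we use a standard compactness argument; compare \cite{Nelson}.

\begin{lem}\label{lem:uniform}
For $v\in S$ there is a compact open subgroup $\widetilde K_v$, depending only on $c_0$ and the local spaces, with the following property. There are unit vectors $\phi_v\in\pi_v^{\widetilde K_v}$ and $\phi_v'\in\sigma_v$ with $\alpha_v(\phi_v'\otimes\phi_v)\gg1$.
\end{lem}

\begin{proof}
The tempered parameters of bounded conductor lie in finitely many compact families, each indexed by the unitary unramified characters $\chi$ of a Levi subgroup. The Vogan packet at $\chi$ consists of the constituents of finitely many representations induced from discrete series twisted by $\chi$.

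Choose a compact open subgroup $U$ in each of the relevant product groups. Let $\mathcal A_U(\chi)$ be the sum, over these induced representations, of the trace of $\alpha$ on the $U$-fixed vectors. By \cite{BPlocal}, this is continuous in $\chi$. At each $\chi$ it is positive for small $U$, because the packet has a distinguished member. It does not decrease when $U$ shrinks. By compactness, $\mathcal A_U\gg1$ for one choice of $U$, which we may take to be a product.

Only the distinguished member contributes to $\mathcal A_U$, and its space of $U$-fixed vectors has bounded dimension. So some member of an orthonormal basis of pure tensors has the required property.
\end{proof}

For $v\in S$ put $\Lambda_v=L_v\oplus\oo_{E,v}e$, where $L_v\subset W_v$ is a fixed lattice so small that $\nu^{-1}L_v$ is integral. We shrink $\widetilde K_v$ so that it stabilizes $\Lambda_v$.

Put $\phi=\otimes\phi_v$, $\phi'=\otimes\phi_v'$, $\widetilde K=\prod_{v<\infty}\widetilde K_v$ and $K_H=\widetilde K\cap H(\A_{F,f})$. By Section \ref{sec:meas},
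\begin{equation}\label{eq:mass}
\vol(\widetilde K)\gg N^{-n-\varepsilon}.
\end{equation}

\begin{prop}\label{prop:lower}
We have
\[
|L(\tfrac12,\Pi\times\Sigma)|\ll(NM)^\varepsilon\,\frac{|P(\phi'\otimes\phi)|^2}{\vol(K_H)\,\|\phi'\|^2\|\phi\|^2}.
\]
\end{prop}

\begin{proof}
Let $T$ be the set of places that are archimedean, lie in $S$, or divide $\fN\fM$. Let $\eta$ be the quadratic character attached to $E/F$. The Ichino--Ikeda formula \cite[Theorem 1.10]{BPLZZ} states that $|P(\phi'\otimes\phi)|^2/(\|\phi'\|^2\|\phi\|^2)$ equals a fixed positive constant times
\[
\frac{L^T(\frac12,\Pi\times\Sigma)\prod_{i=1}^{n+1}L^T(i,\eta^i)}{L^T(1,\Pi,\As^{(-1)^{n+1}})\,L^T(1,\Sigma,\As^{(-1)^n})}
\prod_{v\in T}\alpha_v(\phi_v'\otimes\phi_v)\prod_{v\notin T}\vol(K_{H,v}).
\]
By our choices, the last two products together are $\gg(NM)^{-\varepsilon}\vol(K_H)$.

By temperedness, the Euler factors at the finite places of $T$ are bounded above and below in absolute value. The two Asai $L$-functions are entire \cite{GS}, have conductors $(NM)^{O(1)}$, and satisfy the Ramanujan bound. The Phragm\'en--Lindel\"of principle therefore bounds their values at $1$ by $O((NM)^\varepsilon)$.
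\end{proof}

\subsection{Counting vectors}
Fix a compact set $\Omega_\infty\subset G(F\otimes\R)$. For $x\in H(\A_F)$ let
\[
r(x)=\#\{u\in V:\ \pa{u,u}=m,\ x^{-1}u\in\Omega_\infty e\times\widetilde Ke\}.
\]
Let $Z=\prod_{v\mid\fM}Z_v$, where $Z_v$ is the group of norm one elements of $\oo_{E,v}$, acting on $W_v$ by scalars. This is a compact central subgroup of $H(\A_F)$. We give it the probability measure.

\begin{prop}\label{prop:count}
Uniformly in $x\in H(\A_F)$,
\[
\int_Zr(xz)\,dz\ll M^\varepsilon\big(1+(M/N)^n\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: rescaling.} Write $u=(b/\mu)e+\nu w$ with $b\in E$ and $w\in W$. The condition $\pa{u,u}=m$ becomes
\begin{equation}\label{eq:norm}
b\bar b+\nu\mu\pa{w,w}=\mu^2 .
\end{equation}
Suppose that $u$ is counted by $r(xz)$. We list the local conditions on $b$ and $w$.

Let $v\nmid\fM$ be finite, so that $\Lambda_v=L_v\oplus\oo_{E,v}e$. If $v\notin S$, then $\widetilde K_ve\subset\nu\Lambda_v^\vee=\nu L_v\oplus\oo_{E,v}e$, and we put $\fL_v=L_v$. If $v\in S$, we put $\fL_v=\nu^{-1}L_v$. In both cases $\fL_v$ is an integral lattice, $b$ is integral at $v$, and $x_v^{-1}w\in\fL_v$.

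Let $v\mid\fM$. With the notation of Lemma \ref{lem:II}, put $\fL_v=L_0\oplus\oo_{E,v}w_0$ and $\iota_v(l+tw_0)=t$. Since $\nu$ is a unit at $v$, that lemma shows that $b$ is integral at $v$, that $x_v^{-1}w\in\fL_v$, and that $\iota_v(x_v^{-1}w)\equiv z_vb\bmod m$.

Let $v$ be archimedean. Fix a hermitian norm $\|\cdot\|_v$ on $W_v$ with $|\pa{w,w'}|\leq\|w\|_v\|w'\|_v$. Then $|b_v|\ll\mu_v$ and $\|x_v^{-1}w\|_v^2\ll\mu_v/\nu_v$.

Let $\fL\subset W$ be the lattice with completions $x_v\fL_v$. Let $\iota:\fL\to\oo_E/\fM\oo_E$ be given by the maps $\iota_v\circ x_v^{-1}$. Define a Euclidean norm on $W\otimes_\Q\R$ by
\[
|w|^2=\sum_{v\mid\infty}(\nu_v/\mu_v)\|x_v^{-1}w\|_v^2 .
\]
None of these depends on $z$. We have shown that $r(xz)$ is at most the number of solutions $(b,w)\in\oo_E\times\fL$ of \eqref{eq:norm} with
\[
N_{E/\Q}(b)\ll M^2,\qquad |w|\ll1,\qquad \iota(w)\equiv zb \bmod\fM .
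\]

\emph{Step 2: averaging over the centre.} Given $w$, equation \eqref{eq:norm} determines $b\bar b$. Since $E$ is a CM field, the divisor bound leaves $O(M^\varepsilon)$ choices for $b$. In particular $w=0$ contributes $O(M^\varepsilon)$.

For an ideal $\fD\mid\fM$ of $\oo_F$ with norm $D$, put $\fL_\fD=\{w\in\fL:\iota(w)\equiv0\bmod\fD\}$. Let $\fD$ be the divisor of largest norm with $w\in\fL_\fD$. Then the stabilizer of $\iota(w)$ in $Z$ consists of the $z\equiv1\bmod\fM\fD^{-1}$. It has index $\gg M^{1-\varepsilon}/D$. So for given $(b,w)$, the congruence holds on a subset of $Z$ of measure $\ll M^\varepsilon D/M$. Therefore
\begin{equation}\label{eq:avg}
\int_Zr(xz)\,dz\ll M^\varepsilon\Big(1+\sum_{\fD\mid\fM}\frac DM\,\#\{w\in\fL_\fD\smallsetminus\{0\}:|w|\ll1\}\Big).
\end{equation}

\emph{Step 3: Gram determinants.} Let $w_1,\dots,w_k\in\fL_\fD$ be linearly independent over $E$, and let $\Delta=\det(\pa{w_i,w_j})$. Then $\Delta\neq0$ because $W$ is anisotropic, and $\Delta$ is integral away from $\fM$.

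At $v\mid\fM$ the Gram matrix has the form $A-m^{-1}(t_i\bar t_j)$, where $A$ is integral and each $t_i$ is divisible by $\fD$. The second matrix has rank at most one. So $\Delta\in\oo_{F,v}+\fD^2\fM^{-1}\oo_{F,v}\subset\fD\fM^{-1}\oo_{F,v}$. Hence
\begin{equation}\label{eq:gram}
|N_{F/\Q}(\Delta)|\geq D/M .
\end{equation}

\emph{Step 4: points in a ball.} Suppose that the set counted in \eqref{eq:avg} for a given $\fD$ is nonempty. Let $U$ be its span over $E$, of dimension $k$ with $1\leq k\leq n$. Put $\fL'=\fL_\fD\cap U$. The real vector space $U\otimes_\Q\R$ is spanned by vectors of $\fL'$ of length $O(1)$. So $\fL'$ has covering radius $O(1)$, and the number of its points with $|w|\ll1$ is $O(\operatorname{covol}(\fL')^{-1})$.

Since the class group of $E$ is finite, $\fL'$ has a free $\oo_E$-submodule of bounded index. Let $w_1,\dots,w_k$ be a basis of it. At an archimedean place, the Gram determinant of the $x_v^{-1}w_i$ for $\|\cdot\|_v$ is at least $|\Delta_v|$, because $\|\cdot\|_v$ majorizes the hermitian form. With \eqref{eq:gram} this gives
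\[
\operatorname{covol}(\fL')\gg\prod_{v\mid\infty}(\nu_v/\mu_v)^k|\Delta_v|\gg(N/M)^k\,D/M .
\]
Thus each $\fD$ contributes $O((M/N)^k)$ to the sum in \eqref{eq:avg}, for some $1\leq k\leq n$. There are $O(M^\varepsilon)$ divisors $\fD$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The group $\widetilde K$ acts on $\phi$ by a unitary character $\chi$. Put
\[
f=\Big(\bigotimes_{v\mid\infty}f_v\Big)\otimes\frac{\bar\chi\,\id_{\widetilde K}}{\vol(\widetilde K)},
\]
so that $\pi(f)\phi=\phi$. Let $f^\natural=f*f^*$, where $f^*(g)=\overline{f(g^{-1})}$. Its finite part has absolute value $\id_{\widetilde K}/\vol(\widetilde K)$. Its archimedean part is one of finitely many functions, and we choose $\Omega_\infty$ to contain its support.

We write $\phi$ as the integral of $\phi$ against the automorphic kernel of $f$, and apply Cauchy--Schwarz on the compact quotient $[G]$. This gives
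\[
|P(\phi'\otimes\phi)|^2\leq\|\phi\|^2\int_{[H]}\int_{[H]}\phi'(x)\overline{\phi'(y)}\sum_{\gamma\in G(F)}f^\natural(x^{-1}\gamma y)\,dy\,dx .
\]
We have $|f^\natural(g)|=|f^\natural(g^{-1})|$ and $2|\phi'(x)\phi'(y)|\leq|\phi'(x)|^2+|\phi'(y)|^2$. So the right side is at most
\[
\|\phi\|^2\int_{[H]}|\phi'(x)|^2\sum_{\gamma\in G(F)/H(F)}\int_{H(\A_F)}|f^\natural(x^{-1}\gamma y)|\,dy\,dx .
\]
The inner integral is $O(\vol(K_H)/\vol(\widetilde K))$, and it vanishes unless $x^{-1}\gamma e\in\Omega_\infty e\times\widetilde Ke$. The map $\gamma\mapsto\gamma e$ is injective on $G(F)/H(F)$. Hence
\[
|P(\phi'\otimes\phi)|^2\ll\|\phi\|^2\,\frac{\vol(K_H)}{\vol(\widetilde K)}\int_{[H]}|\phi'(x)|^2\,r(x)\,dx .
\]

The representation $\sigma$ has a unitary central character, so $|\phi'(xz)|=|\phi'(x)|$ for $z\in Z$. We may therefore replace $r(x)$ by $\int_Zr(xz)\,dz$. Propositions \ref{prop:lower} and \ref{prop:count}, together with \eqref{eq:mass}, now give
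\[
|L(\tfrac12,\Pi\times\Sigma)|\ll(NM)^\varepsilon N^n\big(1+(M/N)^n\big)=(NM)^\varepsilon(N^n+M^n). \qed
\]

\subsection{Proof of Corollary \ref{cor:sub}}
In the stated range, both $N^n/M^{n+1}$ and $M^{n-1}/N^n$ are at most $M^{-n\delta}$, and $Q\ll M^{4n+4}$. Theorem \ref{thm:main} then gives
\[
L(\tfrac12,\Pi\times\Sigma)\ll Q^{1/4+\varepsilon}M^{-n\delta/2}\ll Q^{\frac14-\frac{n\delta}{8n+8}+\varepsilon}.
\]
If $N\asymp M$, then $Q\asymp N^{4n+2}$. The bound is then $Q^{n/(4n+2)+\varepsilon}$, and $\frac n{4n+2}=\frac14-\frac1{8n+4}$. \qed

\end{document}
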